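\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ov}{\mathsf{ov}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\sd}{\mathsf{sd}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\im}{\operatorname{Im}}

\title{Universal Codes With Optimal Redundancy From Entropy Sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct small explicit ensembles of binary linear codes that work for all additive noise channels at once and whose redundancy is optimal up to an additive constant. For block length $n$, noise supported on $2^m$ vectors, and error $\eps$, the codes have $m+\log(1/\eps)+O(1)$ parity checks and are indexed by $O(\log n+\log m\cdot\log(\log m/\eps))$ bits. For inverse polylogarithmic error this gives $n^{O(\log\log n)}$ codes, and polynomially many codes come within $O(n^{-1/\log\log n})$ of capacity. The main tool is a new linear lossless condenser that moves entropy to the front of a string, much as a sorting network moves keys. It also gives extractors with optimal entropy loss whose seed, for constant error, has length $O(\log n+\log m\log\log m)$ in place of $O(\log n+\log^2 m)$. For nonlinear codes of constant rate under average error, $\poly(1/\eps)$ explicit codes attain the same redundancy.
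\end{abstract}

\section{Introduction}

No single linear code is reliable over all additive noise channels of a given entropy, since the noise may consist of its own codewords. An ensemble of codes can be. The set of all linear codes of a suitable rate has the property that, whatever the noise distribution, almost every member performs well. An explicit substitute for this large ensemble is judged by two numbers: how many codes it contains and how many parity checks they have.

Cheraghchi \cite{Che09} showed that such universal ensembles of linear codes are equivalent to linear lossless condensers. For noise on $2^m$ vectors of length $n$ and error $\eps$, he obtained $2^n$ codes of redundancy $m+O(\log(1/\eps))$ from hashing. From the condenser of Guruswami, Umans, and Vadhan \cite{GUV09} he obtained $(n/\eps)^{O(1/\alpha)}$ codes of redundancy about $(1+\alpha)m$. The known lower bounds \cite{RT00,CRVW02} leave room for $\poly(n/\eps)$ codes of redundancy $m+\log(1/\eps)+O(1)$.

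Closing this gap is the condenser version of a long-standing problem, namely extracting all the entropy of a weak source with a logarithmic seed. Optimal entropy loss is attained in \cite{GUV09} with seed length $O(\log n+\log m\cdot\log(m/\eps))$, and we know of no shorter seed for lossless condensers of optimal output length. With seed length $O(\log n)$, Dvir, Kopparty, Saraf, and Sudan \cite{DKSS13} and Ta-Shma and Umans \cite{TU12} lose $m/\poly(\log n)$ bits; see \cite{CW26} for a recent account. Other work treats restricted sources. For erasures, Chen, Cheraghchi, and Shagrithaya \cite{CCS25} give ensembles whose size is polynomial in the inverse error and the inverse gap to capacity. For affine sources over $\F_2$, Cohen, Doron, and Goldgraber \cite{CDG26} preserve a constant fraction of the entropy with seed length $\log n+O(1)$.

In this paper we construct linear lossless condensers for arbitrary sources with output length $m+\log(1/\eps)+O(1)$ and seed length
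\begin{equation}\label{eq:seed}
O\big(\log n+\log m\cdot\log(\log m/\eps)\big).
\end{equation}
For $\eps=1/\poly(\log n)$, the resulting ensembles have optimal redundancy and size $n^{O(\log\log n)}$. Their size is polynomial if $m\le n^{O(1/\log\log n)}$. Stopping the construction early gives, for every $m$, polynomially many codes with gap to capacity $O(n^{-1/\log\log n})$. We also obtain linear extractors with optimal entropy loss and seed length \eqref{eq:seed}.

The construction applies invertible linear maps to windows of the input so as to push its entropy into the first $m$ coordinates. Each stage rearranges a window centered at position $m$, up to an error that is a small constant fraction of the window. The next window is half as long. Meanwhile, entropy stranded far to the right and deficiency stranded far to the left are carried toward the center, at all distances in parallel and with one shared seed. A stage therefore needs a seed that depends on its error probability and not on $n$.

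The schedule is modeled on the sorting network of Ajtai, Koml\'os, and Szemer\'edi \cite{AKS83}. Invertible condensers that keep a buffer appear in \cite{RVW02,CRVW02}, and repeated extraction in \cite{WZ99}. Our building blocks use the monotone expanders of Bourgain and Yehudayoff \cite{BY13}. Dvir and Shpilka \cite{DS11} turned monotone expanders into dimension expanders, from which Li and Zhong \cite{LZ23} built linear somewhere condensers. We also use Kakeya-type mergers \cite{LRVW03,DW11,DKSS13}. What we add are mergers whose loss is proportional to the entropy, or to the deficiency, in place of the length, and the way the pieces are combined.

We do not reach $\poly(n/\eps)$ \emph{linear} codes of optimal redundancy in general. Each of our $\log m$ stages must succeed, and this costs the factor $\log(\log m/\eps)$ in \eqref{eq:seed}. Without linearity we do reach the goal, for constant rate and average error: $\poly(1/\eps)$ explicit codes suffice, independently of $n$. This differs from the setting of Bauwens and Zimand \cite{BZ20}, who bound the error for every message and show that $\Omega(\log m)$ shared random bits are then necessary. As in \cite{Che09}, decoding over a general noise distribution is not efficient.

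Section~\ref{sec:prelim} fixes notation and states the results we rely on. Section~\ref{sec:gates} constructs the building blocks, and Section~\ref{sec:sort} assembles them into lossless condensers. Section~\ref{sec:codes} derives the code ensembles, and Section~\ref{sec:ext} the extractors. Proofs of four auxiliary statements are in the Appendix.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, errors satisfy $0<\eps\le1/2$, and $x_+:=\max(x,0)$. A family of maps is \emph{explicit} if each member can be evaluated from its index in time $\poly(n,\log(1/\eps))$.

\subsection{Additive Noise Channels}

A code is an encoder from a message set $\cM$ to $\F_2^n$, with image $C$. Its \emph{redundancy} is $n-\log|\cM|$. The channel adds a vector drawn from an arbitrary distribution $P$ on $\F_2^n$. Let $p_e(C,P)$ be the error probability of maximum likelihood decoding for a uniform message. For a linear code, syndrome decoding attains this error for every message. With $S_t:=\{z: P(z)>t\}$,
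\begin{equation}\label{eq:ml}
1-p_e(C,P)=\frac1{|\cM|}\sum_y\max_{c\in C}P(y-c)=\int_0^\infty\frac{|C+S_t|}{|\cM|}\,dt .
\end{equation}
Let $p^*(m,P):=1-\int_0^\infty\min(|S_t|,2^m)\,dt$ be the mass outside the $2^m$ likeliest noise vectors. By \eqref{eq:ml}, every code of redundancy at most $m$ has error at least $p^*(m,P)$, even one designed for $P$.

\begin{defn}
An ensemble $(C_u)$ of codes with a common message set is \emph{$(m,\eps)$-universal} if $\E_u\,p_e(C_u,P)\le p^*(m,P)+\eps$ for every $P$.
\end{defn}

By \eqref{eq:ml}, a sufficient condition for universality is
\begin{equation}\label{eq:univ}
\E_u|C_u+S|\ge(1-\eps)|\cM||S|\qquad\text{whenever }|S|\le2^m .
\end{equation}

\subsection{Extractors and Condensers}

A \emph{measure} is a function $\mu\colon\F_2^n\to[0,\infty)$. We write $|\mu|$ for its total mass and $f\mu$ for its image under a map $f$. Its \emph{overflow} at level $h$ is
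\[
\ov_h(\mu):=\sum_z\big(\mu(z)-2^{-h}\big)_+ .
\]
Overflow is monotone, convex, superadditive, and $1$-Lipschitz in the $\ell_1$ norm.

\begin{defn}
A family of linear maps $f_u\colon\F_2^n\to\F_2^r$, indexed by a seed $u\in\{0,1\}^d$, is an \emph{$a\to_\eps a'$ condenser} (where $a'\le r$) if $\E_u\,\ov_{a'}(f_uP)\le\eps$ for every distribution $P$ of min-entropy at least $a$. It is \emph{lossless} if $a'=a$, and an \emph{$(a,\eps)$-extractor} if $a'=r$.
\end{defn}

The overflow of a distribution is its statistical distance from having min-entropy $a'$, so these are the usual strong condensers. They compose, with seeds and errors adding. Dropping $t$ output bits costs at most $t$ bits of output entropy. If $r\le n$ we may take each $f_u$ to be surjective, since replacing dependent rows by independent ones only splits fibers. Linearity lets us apply a condenser to measures of less than full mass.

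\begin{prop}\label{prop:scale}
Let $f$ be an $a\to_\eps a'$ condenser on $\F_2^n$ with $a\le n-\log(1/\eps)$. If $|\mu|\le2^{-h}$ and $\max\mu\le2^{-h-a}$, then $\E_u\,\ov_{h+a'}(f_u\mu)\le4\eps|\mu|$.
\end{prop}

We use three known constructions.

\subsubsection{Almost Universal Hashing}
The following is standard \cite{AGHP92,GW97,SZ99}.

\begin{lem}\label{lem:hash}
There is an explicit family of linear maps $h_u\colon\F_2^n\to\F_2^r$ with seed length $2\max(r,\lceil\log(n/\delta)\rceil)$ such that $2^{-r}\le\Pr_u[h_u(x)=0]\le2^{-r}+\delta$ for all $x\ne0$. Consequently, for an integer $a$ and $t:=\lceil\log(1/\eps)\rceil$, the following exist explicitly on $\F_2^n$ with seed length $O(a+\log(n/\eps))$:
\begin{enumerate}
\item[(a)] an $a\to_\eps a$ condenser of output length $a+t+1$;
\item[(b)] an $(a,\eps)$-extractor of output length $a-2t$;
\item[(c)] an $(n-a,\eps)$-extractor of output length $n-a-2t-1$.
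\end{enumerate}
\end{lem}

\subsubsection{The Guruswami-Umans-Vadhan Condenser}
We need the linear version of this condenser.

\begin{thm}[\cite{GUV09,Che09}]\label{thm:guv}
For $m\le n$ there is an explicit linear $m\to_\eps m$ condenser on $\F_2^n$ with seed length $O(\log(n/\eps))$ and output length at most $3m/2+O(\log(n/\eps))$.
\end{thm}

\subsubsection{Monotone Expanders}
A \emph{monotone matching} on $[M]$ is the graph of a strictly increasing partial map from $[M]$ to $[M]$.

\begin{thm}[\cite{BY13}]\label{thm:by}
There are constants $c>0$ and $d_0$ such that, for every large $M$, one can construct in polynomial time $d_0$ monotone matchings on $[M]$ in whose union every set $I$ with $|I|\le M/2$ has at least $(1+c)|I|$ neighbors.
\end{thm}

Below, $\E\phi$ and $\sd(\phi)$ denote the mean and standard deviation of $\phi_i$ for uniform $i\in[M]$.

\begin{coro}\label{coro:match}
For every $\lambda\in(0,1)$ there is $\gamma\in(0,1]$ such that, for large $M$, there is an explicit list of $O_\lambda(1)$ monotone matchings $\sigma$, each with exactly $M':=\lfloor\gamma M\rfloor$ edges, for which all nonnegative $\phi,\psi$ satisfy
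\[
\E_\sigma\sum_{(i,j)\in\sigma}\phi_i\psi_j\le(1+\lambda)M'\big(\E\phi\,\E\psi+\lambda\,\sd(\phi)\,\sd(\psi)\big).
\]
\end{coro}

\subsection{Condensing Inside a Window}

A measure has \emph{entropy $h$ at position $i$} if every value of the first $i$ coordinates has mass at most $2^{-h}$. It then also has entropy $h$ at position $i+1$ and entropy $h-1$ at position $i-1$. To \emph{apply} a condenser to the window $(i,k]$, we extend each $f_u$ to an invertible linear map whose first outputs are those of $f_u$, and let this map act on coordinates $i+1,\dots,k$.

\begin{lem}\label{lem:window}
Let $|\mu|\le1$, and let $\mu$ have entropy $h$ at position $i$ and entropy $h+a$ at position $k$, where $a\le k-i-\log(1/\eps)$. Apply to $(i,k]$ an $a\to_\eps a'$ condenser of output length $r\le k-i$. After removing mass at most $4\eps$ on average over the seed, the image of $\mu$ has entropy $h+a'$ at position $i+r$. All entropy bounds at positions not strictly between $i$ and $k$ are kept. The same holds for $s$ disjoint windows treated with a common seed, with average loss at most $4s\eps$.
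\end{lem}

\begin{proof}
Fix a value of the first $i$ coordinates and apply Proposition~\ref{prop:scale} to the induced measure on the window. Summing over these values bounds the average overflow at position $i+r$ by $4\eps$, and we remove this overflow. A prefix that does not end inside the window is merely renamed, so its bound persists. For the same reason, the overflow in one window is unaffected by the maps applied to the others.
\end{proof}

We use the lemma repeatedly with independent seeds, starting from a source. Suppose that this ends with entropy $h$ at position $r$ and a total average loss of $\eps$. Then the first $r$ coordinates of the composed map form a condenser with output entropy $h$ and error $\eps$.

\section{Condensers With Seeds Independent of the Length}\label{sec:gates}

This section constructs three condensers with seed length $O(\log(1/\eps))$. We first give families in which \emph{some} member has a large image on any given set. We then show that a random linear combination of the members is nearly as good.

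\subsection{Families With One Good Member}

The first family hashes pairs of blocks along a monotone matching. Its loss is governed by the product of two entropy rates, as in a polarization step for erasures \cite{Ari09}.

\begin{lem}\label{lem:low}
For every $\eta\in(0,1)$ there are constants $b$ and $\gamma'>0$ such that the following holds for large $n$. Let $N:=b\lfloor n/2b\rfloor$, and let $A$ and $B$ be the first and the next $N$ coordinates of $\F_2^n$. There are $O_\eta(1)$ explicit linear maps $\F_2^n\to\F_2^{n-t}$, with $\gamma'n\le t\le N$, such that for every nonempty set $S$ one of them satisfies
\[
\log|\pi(S)|\ge\log|S|-t\big(\rho_A\rho_B+\eta(\rho_A+\rho_B)\big).
\]
Here $2^{\rho_AN}$ and $2^{\rho_BN}$ are the sizes of the projections of $S$ to $A$ and $B$.
\end{lem}

\begin{proof}
Let $\lambda=\theta=\eta/4$, and cut $A$ and $B$ into $M=N/b$ blocks of $b$ bits. Take a matching $\sigma$ from Corollary~\ref{coro:match} and a linear map $h\colon\F_2^{2b}\to\F_2^b$. The map $\pi_{\sigma,h}$ replaces each matched pair $(A_i,B_j)$ by $h(A_i,B_j)$ and copies all other coordinates, so $t=M'b$. We choose $\sigma$ and $h$ uniformly.

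\emph{One pair.} Let $Q=Q_1\times Q_2$ be a product distribution on $\F_2^b\times\F_2^b$. For $c=(c_1,c_2)$ in its support, put $s=-\log Q_1(c_1)$ and $s'=-\log Q_2(c_2)$, and let a bar denote truncation, $\bar s=\min(s,b)$. We claim that for large $b$ there are distributions $R_h(\cdot\mid z)$ on $\F_2^{2b}$ with
\begin{equation}\label{eq:pair}
\E_h\big[-\log R_h(c\mid h(c))\big]\le\bar s\bar s'/b+\theta(s+s').
\end{equation}
Let $c^*$ be a likeliest point of $Q$. If $z=h(c^*)$, let $R_h(\cdot\mid z)$ be $\theta Q$ plus a point mass $1-\theta$ at $c^*$. Otherwise let it be proportional, on $h^{-1}(z)$, to
\[
W(c):=\max(Q_1(c_1),2^{-b})\max(Q_2(c_2),2^{-b})=2^{-\bar s-\bar s'},
\]
a function of total mass at most $4$.

For $c=c^*$, \eqref{eq:pair} follows from $1-\theta+\theta Q(c)\ge Q(c)^\theta$. For $c\ne c^*$ we have $s+s'\ge1$. Since distinct points collide with probability $2^{-b}$, Jensen's inequality bounds the left side of \eqref{eq:pair} by
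\[
2^{-b}\big(s+s'+\log(1/\theta)\big)+\log\big(1+2^{\bar s+\bar s'-b+2}\big).
\]
If $\bar s+\bar s'\le b/2$, the last term is at most $2^{3-b/2}$. Otherwise it is at most $3+(\bar s+\bar s'-b)_+\le6(s+s')/b+\bar s\bar s'/b$. This proves \eqref{eq:pair} for large $b$.

\emph{All pairs.} Let $Q_A$ be uniform on the projection of $S$ to $A$, and define $Q_B$ likewise. For a point of $S$ put $s_i=-\log Q_A(A_i\mid A_{<i})$ and $s'_j=-\log Q_B(B_j\mid B_{<j})$. These have means $b\rho_A$ and $b\rho_B$ over $[M]$.

Visit the matched pairs in increasing order. By monotonicity, on reaching $(i,j)$ the output and the earlier pairs determine $A_{<i}$ and $B_{<j}$. We may therefore use $R_h$ for $Q=Q_A(\cdot\mid A_{<i})\times Q_B(\cdot\mid B_{<j})$. The product of these distributions has mass at most one on each fiber of $\pi=\pi_{\sigma,h}$. For $X$ uniform on $S$, Gibbs' inequality and \eqref{eq:pair} give
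\[
\E_{\sigma,h}H(X\mid\pi(X))\le\E_X\E_\sigma\sum_{(i,j)\in\sigma}\big(\bar s_i\bar s'_j/b+\theta(s_i+s'_j)\big).
\]
We have $\sd(\bar s)^2\le b^2\rho_A$ and $\sd(\bar s')^2\le b^2\rho_B$. By Corollary~\ref{coro:match}, the right side is at most
\[
(1+\lambda)t\big(\rho_A\rho_B+\lambda\sqrt{\rho_A\rho_B}+\theta(\rho_A+\rho_B)\big)\le t\big(\rho_A\rho_B+\eta(\rho_A+\rho_B)\big).
\]
Finally, $\log|\pi(S)|\ge H(\pi(X))=\log|S|-H(X\mid\pi(X))$.
\end{proof}

\begin{coro}\label{coro:low}
For every $\delta\in(0,1)$ there are $\alpha>0$ and $\beta\in(0,\delta]$ such that, for large $n$, there are explicit families of $O_\delta(1)$ linear maps on $\F_2^n$ as follows.
\begin{enumerate}
\item[(a)] The output length is $\lfloor n/4\rfloor$, and if $|S|\le2^{\alpha n}$ then some member has $|\pi(S)|\ge|S|^{1-\delta}$.
\item[(b)] The output length is $r=\lfloor\beta n\rfloor$, and if $|S|\ge2^{\delta n}$ then some member has $|\pi(S)|\ge2^{(1-\delta)r}$.
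\end{enumerate}
\end{coro}

\begin{proof}
(a) Compose maps from Lemma~\ref{lem:low}, with $\eta=\delta/48$, until the length is at most $n/4$, and pad with zeros. This takes a bounded number of steps. In each step $\rho_A,\rho_B\le12\log|S|/n$, and the values of $t$ sum to at most $n$. The total loss is at most $12(12\alpha+2\eta)\log|S|$, which is $\delta\log|S|$ for $\alpha=\delta/288$.

(b) Call $\rho=\log|S|/n$ the rate of $S$. Suppose that $\delta\le\rho\le1-\delta/2$, and use Lemma~\ref{lem:low} with $\eta=\delta^2/12$. Either the projection to $A$ or to $B$ has rate at least $\rho+\eta$, or some map of the lemma loses at most $t((\rho+\eta)^2+2\eta)\le t(\rho-\eta)$. In the latter case the image has rate at least $\rho+\eta\gamma'$. Each of these maps keeps a third of the length or more.

After a bounded number of steps, some composition therefore has an image of rate at least $1-\delta/2$ and length $n'\ge\beta_0n$, for a constant $\beta_0\in(0,1]$. Let $\beta=\beta_0\delta/2$ and cut this image into segments of length $r$, ignoring fewer than $r\le\delta n'/2$ bits. The projection to some segment has rate at least $1-\delta$. The family consists of all such compositions followed by a segment.
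\end{proof}

The second family is for dense sets. It is described by its kernels, and it is linear over an extension field.

\begin{lem}\label{lem:high}
For every $\eta\in(0,1)$ there are constants $\alpha>0$, $\gamma\in(0,1]$ and $D$ such that the following holds for all large $\ell$ and $M$. Let $q=2^\ell$, $n=4M\ell$, and $r=\lfloor\gamma M\rfloor\ell$. There is an explicit $\F_q$-space $\cG$, of dimension at most $D$, of $\F_q$-linear maps $\F_q^{(n-r)/\ell}\to\F_q^{n/\ell}$ with this property: if $\Delta\le\alpha n$ and $S$ has density at least $2^{-\Delta}$, then $S+\im G$ has density at least $2^{-\eta\Delta r/n-1}$ for some $G\in\cG$.
\end{lem}

\begin{proof}
Use Corollary~\ref{coro:match} with $\lambda=\eta/200$. Let $\alpha=\lambda/32$ and $\ell\ge2000/\eta$. Write a point as $(A,B)$, each half consisting of $M$ blocks from $\F_q^2$. For a matching $\sigma$ and $\omega\in\F_q$, let $\pi_{\sigma,\omega}$ output
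\[
Z_{ij}:=A_{i,1}+B_{j,1}+\omega(A_{i,2}+B_{j,2}),\qquad(i,j)\in\sigma .
\]
Solving $Z_{ij}=0$ for $A_{i,1}$ presents the kernel as the image of a map $G_\sigma+\omega G'_\sigma$. Let $\cG$ be the span of all $G_\sigma$ and $G'_\sigma$.

Let $X=(A,B)$ be uniform on $S$, and let $\KL$ denote divergence from uniform, in nats. The density of $S+\ker\pi$ equals that of $\pi(S)$, which is at least $e^{-\KL(\pi(X))}$. It suffices to prove
\begin{equation}\label{eq:goal}
\E_{\sigma,\omega}\KL(\pi_{\sigma,\omega}(X))\le(\eta\Delta r/n+1)\ln2 .
\end{equation}
Densities, integrals and norms below are with respect to uniform distributions. The divergence of a density $g$ is $\int\Phi(g)$, where $\Phi(x):=x\ln x-x+1$. We use
\[
\Phi(x)\le(x-1)^2\le2\max(x,1)\Phi(x).
\]

\emph{Bad blocks.} Let $g_i$ be the density of $A_i$ given $(A_{<i},B)$, set to $1$ if the condition has probability zero. Put $d_i:=\E\int\Phi(g_i)$. The chain rule gives $\sum_id_i\le\Delta$. Let $I=I(X)$ be the set of $i$ with $g_i(A_i)>\sqrt q$. Since $\Phi(x)\ge x\ell/4$ for $x>\sqrt q$, we have $\Pr[i\in I]\le4d_i/\ell$. Define $d'_j$ and $J$ in the same way from the density of $B_j$ given $(A,B_{<j})$. Then $\E|I|,\E|J|\le4\Delta/\ell$.

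For a uniform point of the whole space, $i\in I$ has probability at most $q^{-1/2}$ given $(A_{<i},B)$. A union bound over subsets of $[M]$ gives, for our $X$,
\begin{equation}\label{eq:tail}
\Pr[|I|>\lambda M]\le2^{\Delta}2^Mq^{-\lambda M/2}\le2^{-\lambda n/16}.
\end{equation}

\emph{One output symbol.} Fix $(i,j)$ and $\omega$, and condition on $(A_{<i},B_{<j})$. Write the density of $Z_{ij}$ as $\rho=\rho_0+\rho_1+\rho_2$. The three terms are the contributions of the events $\{i\notin I\}$, $\{i\in I,j\notin J\}$, and $\{i\in I,j\in J\}$. Let $\theta:=\int(\rho_1+\rho_2)$. Let $\xi$ and $\xi'$ be the mean-zero parts of the contributions of $\{i\notin I\}$ and $\{j\notin J\}$. Then $\rho_0=1-\theta+\xi$ and $\rho_1\le1+\xi'$.

The latter bound gives $\int\rho_1^2\le\theta+\frac12\int\rho_1^2+\frac12\|\xi'\|_2^2$, that is, $\int\rho_1^2\le2\theta+\|\xi'\|_2^2$. Since $\Phi$ is convex and $\rho\le q$,
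\begin{equation}\label{eq:symbol}
\int\Phi(\rho)\le\int(\xi-\theta+\rho_1)^2+\ell\int\rho_2
\le9\theta+3\|\xi\|_2^2+3\|\xi'\|_2^2+\ell\int\rho_2 .
\end{equation}

To bound $\xi$, condition further on all of $B$, which by convexity cannot decrease the average of $\|\xi\|_2^2$. Let $g^\circ$ be $g_i$ with its values above $\sqrt q$ replaced by zero. Up to sign, the Fourier coefficient of $\xi$ at $w\ne0$ is now that of $g^\circ$ at $(w,\omega w)$. Each character occurs for at most one $\omega$, so
\[
\E_\omega\|\xi\|_2^2\le q^{-1}\int(g^\circ-1)^2\le2q^{-1/2}\int\Phi(g_i).
\]
The same argument applies to $\xi'$. Hence the average of \eqref{eq:symbol}, over $\omega$ and the conditioning, is at most
\begin{equation}\label{eq:col}
\frac{40}{\ell}(d_i+d'_j)+\ell\Pr[i\in I,\ j\in J].
\end{equation}

\emph{All output symbols.} By monotonicity, the symbols preceding $Z_{ij}$ are functions of $(A_{<i},B_{<j})$. By the chain rule and convexity, the left side of \eqref{eq:goal} is at most the sum of \eqref{eq:col} over $(i,j)\in\sigma$, averaged over $\sigma$. The sets $I$ and $J$ do not depend on $\sigma$, so Corollary~\ref{coro:match} bounds this by
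\[
2M'\left(\frac{80\Delta}{\ell M}+\ell\,\E\left[\frac{|I||J|}{M^2}+\lambda\frac{\sqrt{|I||J|}}{M}\right]\right).
\]
By \eqref{eq:tail} and the bounds on $\E|I|$ and $\E|J|$, this is at most
\[
\frac{M'}{M}\Delta\Big(\frac{160}\ell+16\lambda\Big)+n2^{-\lambda n/16}\le0.64\,\eta\Delta\frac rn+\frac12
\]
for large $n$, where we used $M'/M=4r/n$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{From One Member to Most}

We use the following form of the finite field Kakeya bound. It combines the multiplicity argument of \cite{DKSS13} with random translations as in \cite{EOT10}.

\begin{lem}\label{lem:kakeya}
Let $U,E\subseteq\F_q^s$ and $0<\delta\le1$. Suppose that for each $z\in U$ there is $v\in\F_q^s$ such that $z+tv\in E$ for at least $\delta q$ values of $t\in\F_q$. Then $|U|\le(8/\delta)^s|E|$.
\end{lem}

In the next two lemmas $q=2^\ell$ and $\eta\in(0,1)$. A direct use of Lemma~\ref{lem:kakeya} would lose a constant fraction of the \emph{length}. We avoid this by passing to a quotient of small dimension in the first proof, and to a subspace of small dimension in the second.

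\begin{lem}\label{lem:primal}
Let $\pi_1,\dots,\pi_D\colon\F_2^n\to\F_2^r$ be explicit linear maps such that every $S$ with $|S|\ge2^a$ has $|\pi_i(S)|\ge2^{a'}$ for some $i$. If $\ell\ge\eta^{-1}\log(16/\eps)$, there is an explicit
\[
a+\log(1/\eps)\ \to_{2\eps}\ (1-\eta)a'-(D+3)\ell
\]
condenser with output length $r$ and seed length $D\ell$.
\end{lem}

\begin{proof}
Pad the outputs to vectors over $\F_q$, and let $f_y:=\sum_iy_i\pi_i$ for $y\in\F_q^D$. We show that $f$ has output entropy $a'':=(1-\eta)a'-(D+2)\ell$. Truncating to $r$ bits then costs less than $\ell$.

Fix a source. Let $T_y$ be the set of outputs of $f_y$ of probability above $2^{-a''}$, and let $E:=\bigcup_yT_y$, so that $|E|<2^{D\ell+a''}$. Let $S$ be the set of $x$ with $\Pr_y[f_y(x)\in T_y]\ge\eps$. If $|S|<2^a$, then $S$ has probability at most $\eps$, and the average overflow is at most $2\eps$.

Otherwise, take $i$ with $|\pi_i(S)|\ge2^{a'}$, and let $e_i$ be the $i$th unit vector. For $t\ne0$ and uniform $v$, the seed $e_i+tv$ is uniform. So each $x\in S$ has a $v$ such that $\pi_i(x)+tf_v(x)\in E$ for at least $\eps q/2$ values of $t$.

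Let $s:=\lceil a'/\ell\rceil$. Under a random $\F_q$-linear map to $\F_q^s$, two independent uniform elements of $\pi_i(S)$ collide with probability at most $2^{1-a'}$. Some such map therefore sends $\pi_i(S)$ to at least $2^{a'-1}$ points. It preserves lines, so Lemma~\ref{lem:kakeya} gives
\[
2^{a'-1}\le(16/\eps)^s|E|<2^{\eta a'+\ell}\,2^{D\ell+a''}=2^{a'-\ell},
\]
a contradiction.
\end{proof}

\begin{lem}\label{lem:dual}
Let $G_1,\dots,G_D\colon\F_q^{(n-r)/\ell}\to\F_q^{n/\ell}$ be explicit $\F_q$-linear maps, and put $G_y:=\sum_iy_iG_i$. Suppose that for every $S$ of density at least $2^{-\Delta}$, some $S+\im G_y$ has density at least $2^{-e}$. If $\ell\ge D\eta^{-1}\log(16/\eps)$, there is an explicit
\[
n-\Delta+\log(2/\eps)\ \to_{2\eps}\ r-e',\qquad e':=e+\eta\Delta+(2D+3)\ell,
\]
condenser with output length $r$ and seed length $D\ell$.
\end{lem}

\begin{proof}
For $y\in\F_q^D$, let $f_y$ be a linear surjection onto $\F_2^r$ that vanishes on $\im G_y$. Fix a source, and let $E_y$ be the preimage of the outputs of probability above $2^{e'-r}$. This set is invariant under $\im G_y$, and $E:=\bigcup_yE_y$ has density below $2^{D\ell-e'}$. Let $S$ be the set of $x$ with $\Pr_y[x\in E_y]\ge\eps$. As before, we are done if $S$ has density below $2^{1-\Delta}$. Suppose that it does not.

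Put $\theta:=2^{-\Delta}q^{-D}$. As long as $S$ meets a coset of some $\im G_y$ in a nonempty set of relative density below $\theta$, delete that part of $S$. The total density deleted is at most $q^D\theta$, so the remaining set $S'$ has density at least $2^{-\Delta}$. Choose $y_0$ such that $U:=S'+\im G_{y_0}$ has density at least $2^{-e}$. For every $z\in U$, at least a $\theta$ fraction of the vectors $w$ satisfy $z+G_{y_0}w\in S'$.

Let $k:=\lceil\Delta/\ell\rceil+D$, and pick $w_0,\dots,w_k$ independently and uniformly. The $q^k\ge1/\theta$ points $w_0+\sum_{j\ge1}c_jw_j$ are uniform and pairwise independent. By the second moment method, for each $z\in U$ one of them is such a $w$ with probability at least $1/2$. Fix $w_0,\dots,w_k$ that serve a subset $U'\subseteq U$ of density at least $2^{-e-1}$. Let $W$ be the span of all $G_iw_j$, so that $\dim W\le D(k+1)$.

Let $z\in U'$, with $x=z+G_{y_0}w\in S'$. There is a $v$ such that $x\in E_{y_0+tv}$ for at least $\eps q/2$ values of $t$. For these $t$, invariance gives
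\[
z+tG_vw=x+G_{y_0+tv}w\in E,
\]
and the direction $G_vw$ lies in $W$. Apply Lemma~\ref{lem:kakeya} in each coset of $W$ and sum. This gives
\[
2^{-e-1}<(16/\eps)^{D(k+1)}2^{D\ell-e'}\le2^{\eta\Delta+(2D+2)\ell-e'}=2^{-e-\ell},
\]
a contradiction.
\end{proof}

\subsection{The Three Building Blocks}

\begin{prop}\label{prop:gates}
For every $\eta\in(0,1)$ there are constants $\alpha\in(0,1/2]$ and $K\ge2$ such that, with $\tau:=K\log(1/\eps)$, the following explicit condensers on $\F_2^n$ exist with seed length $O_\eta(\log(1/\eps))$.
\begin{enumerate}
\item[(i)] For $\tau\le a\le\alpha n$: an $a\to_\eps(1-\eta)a$ condenser of output length $\lfloor n/4\rfloor$.
\item[(ii)] For $\tau\le a\le\alpha n$ and $r\le3n/4$: an $n-a\to_\eps r-\eta a$ condenser of output length $r$.
\item[(iii)] For $n\ge\tau$ and $m\le n$: an $m\to_\eps m-\eta n$ condenser of output length $m$.
\end{enumerate}
\end{prop}

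\begin{proof}
Each part uses a bounded number of steps. We give each step an error that is a small constant multiple of $\eps$, and take $\ell=\Theta(\log(1/\eps))$. The constant $K$ is chosen last. It absorbs all terms $O(\ell)$ and makes all lengths large enough.

(i) Combine Corollary~\ref{coro:low}(a) with Lemma~\ref{lem:primal}, using $\eta/3$ in both.

(ii) Take $\alpha_0$ and $\gamma$ from Lemma~\ref{lem:high} for a small parameter $\eta_0$. Given a source of length $n'$ and min-entropy $n'-a$, with $a\le\alpha_0n'/4$, drop fewer than $4\ell$ bits so that the length is a multiple of $4\ell$. Then use Lemma~\ref{lem:dual} with parameter $\eta_0\gamma$ and $\Delta=a+O(\ell)\le2a$. The result is a condenser with output length $r'$, where $\gamma n'/16\le r'\le n'/4$, and output entropy at least
\[
r'-4\eta_0ar'/n'-2\eta_0\gamma a-O(\ell)\ge r'-40\eta_0ar'/n'.
\]

Start at $i=0$. While $i<3n/4$, apply this condenser to the window $(i,n]$ and advance $i$ by $r'$. Lemma~\ref{lem:window} applies because entropy $i-e$ at position $i$ and entropy $n-a$ at position $n$ differ by at least $(n-i)-a$. We have $n'\ge n/4$ throughout, so $\alpha=\alpha_0/16$ suffices. The lengths $r'$ sum to at most $n$. We end with entropy $i-160\eta_0a$ at a position $i\ge r$. Take $\eta_0=\eta/160$.

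(iii) Let $\delta=\eta/5$. Corollary~\ref{coro:low}(b) and Lemma~\ref{lem:primal} give, on length $n'$, a condenser from entropy $2\delta n'$ to entropy $(1-3\delta)r'$ with output length $r'=\lfloor\beta n'\rfloor$. Start at $i=0$. While $i\le m-2\delta n$, apply it to $(i,n]$ and advance $i$ by $r'$. By Lemma~\ref{lem:window}, we maintain entropy $(1-3\delta)i$ at position $i$ and entropy $m$ at position $n$. We end with $m-2\delta n<i\le m$, and hence with entropy at least $m-5\delta n$ at position $m$.
\end{proof}

\section{Sorting Entropy}\label{sec:sort}

Part (iii) of Proposition~\ref{prop:gates} leaves a constant fraction of the window unsorted. We now show that this loss can be halved again and again, at a cost that does not grow with the length.

\begin{thm}\label{thm:sort}
For all integers $m,p\ge1$ there is an explicit $m\to_\eps m-\Delta$ condenser from $\F_2^{2m}$ to $\F_2^m$ with seed length $O(p\log(p/\eps))$, where
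\[
\Delta=O\big(m2^{-p}+p\log(p/\eps)\big).
\]
\end{thm}

\begin{proof}
Use Proposition~\ref{prop:gates} with error $\eps_0:=\eps/(36p^2)$. Take parts (i) and (ii) with $\eta=1/64$, which determines $\alpha$. Take part (iii) with $\eta=\beta:=2^{-12}\alpha$. Let $\tau=O(\log(p/\eps))$ be large enough for all three.

Put $w_j:=\lfloor m2^{-j}\rfloor$. We say that \emph{level $j$ has excess $E$} if the current measure has entropy $m-w_j-E$ at position $m-w_j$ and entropy $m-E$ at position $m+w_j$. Level $0$ always has excess $0$. Let $\mathcal I(A,J)$ be the statement that
\[
\text{level $j$ has excess }E_j:=A8^j+j\tau\quad\text{for all }0\le j\le J .
\]
Let $A_t:=\beta m16^{-t}$. Initially $\mathcal I(A_0,0)$ holds. Stage $t$ is run if $t<p$ and $m2^{-t}\ge16\tau/\alpha$. It turns $\mathcal I(A_t,t)$ into $\mathcal I(A_{t+1},t+1)$ by one central step and two sweeps.

\emph{The central step.} The entropy bounds at the two ends of $(m-w_t,m+w_t]$ differ by $w_t$. Apply (iii) to this window, with input entropy and output length $w_t$. By Lemma~\ref{lem:window}, we get entropy $m-E_t-2\beta w_t$ at position $m$, and levels up to $t$ are unaffected. Every level above $t$ then has excess
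\[
E_t+2\beta w_t\le3A_t8^t+t\tau .
\]
In particular, $\mathcal I(A_t,t+3)$ holds.

\emph{A sweep.} Assume $\mathcal I(A,J)$ with $A\le A_t$ and $J\le t+3$. We will obtain $\mathcal I(A/4,J-1)$. For $1\le j\le J-1$, consider the two windows
\[
(m-w_{j-1},\,m-w_{j+1}]\qquad\text{and}\qquad(m+w_{j+1},\,m+w_{j-1}].
\]
They have the same length $N\ge m2^{-t-2}$. Put $a:=E_{j+1}-E_{j-1}$. Then
\[
\tau\le a\le2^9\beta m2^{-t}+2\tau\le\alpha N .
\]
The entropy bounds differ by $N-a$ across the left window and by $a$ across the right one. Apply (ii) to the left window with output length $w_{j-1}-w_j\le3N/4$. Apply (i) to the right window, whose output fits before position $m+w_j$ because $N/4\le w_j-w_{j+1}$. By Lemma~\ref{lem:window}, level $j$ now has excess
\[
E_{j-1}+\frac a{64}\le\frac A8\,8^j+(j-1)\tau+\frac A8\,8^j+\frac\tau{32}\le\frac A4\,8^j+j\tau .
\]
The windows with $j$ odd are disjoint and contain no even level in their interiors, and likewise with the parities exchanged. We treat all odd $j$ with one seed and then all even $j$ with another. The second half uses only the old bounds at odd levels and preserves the new ones. This gives $\mathcal I(A/4,J-1)$.

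Two sweeps lead from $\mathcal I(A_t,t+3)$ to $\mathcal I(A_t/16,t+1)$, as required.

\emph{Parameters.} Each stage uses five seeds of length $O(\log(1/\eps_0))$ and at most $9p$ windows. The total average loss of mass is at most $9p^2\cdot4\eps_0=\eps$. When the process stops, either $t=p$ or $m2^{-t}<16\tau/\alpha$. The entropy at position $m$ is at least that at position $m-w_t$. Hence $\Delta\le w_t+E_t=O(m2^{-p}+p\tau)$.
\end{proof}

Once $\Delta$ is comparable to the seed length, hashing removes it.

\begin{thm}\label{thm:cond}
For integers $2\le m\le n$ there are explicit linear $m\to_\eps m$ condensers $\F_2^n\to\F_2^r$ with either of the following sets of parameters.
\begin{enumerate}
\item[(a)] $r=m+\log(1/\eps)+O(1)$ and $d=O(\log n+\log m\cdot\log(\log m/\eps))$.
\item[(b)] For any integer $p\ge1$: $d=O(d_p)$ and $r=m+O(m2^{-p}+d_p)$, where $d_p:=\log(n/\eps)+p\log(p/\eps)$.
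\end{enumerate}
\end{thm}

\begin{proof}
It suffices to attain error $O(\eps)$. If $m=O(\log(n/\eps))$, use Lemma~\ref{lem:hash}(a). Otherwise Theorem~\ref{thm:guv} condenses the source losslessly into $2m$ bits. Apply Theorem~\ref{thm:sort} to the window $(0,2m]$. This gives entropy $m-\Delta$ at position $m$ and entropy $m$ at position $2m$. We take $\Delta$ to be an integer no smaller than $t:=\lceil\log(1/\eps)\rceil$.

(b) Apply Theorem~\ref{thm:guv} to the window $(m,2m]$ with input entropy $\Delta$. We get entropy $m$ at position $m+O(\Delta+\log(m/\eps))$. If Lemma~\ref{lem:window} does not apply because the window is too short, then $m=O(\Delta+\log(m/\eps))$ and we output all $2m$ bits.

(a) Let $p=\lceil\log m\rceil$ and $s:=\Delta+2t+1=O(\log m\cdot\log(\log m/\eps))$. If $m<s$, use Lemma~\ref{lem:hash}(a) directly. Otherwise apply Lemma~\ref{lem:hash}(c) to $(0,m]$, which gives
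\begin{equation}\label{eq:state}
\text{entropy $m-s$ at position $m-s$, and entropy $m$ at position $2m$.}
\end{equation}
Then apply Lemma~\ref{lem:hash}(a) to $(m-s,2m]$ with input entropy $s$. We get entropy $m$ at position $m+t+1$. The last two seeds have length $O(s+\log(m/\eps))$.
\end{proof}

\section{Codes for Additive Noise Channels}\label{sec:codes}

\subsection{Linear Codes}

As in \cite{Che09}, each seed of a condenser gives a parity check matrix.

\begin{thm}\label{thm:main}
For $2\le m\le n$ and either choice of $r$ and $d$ in Theorem~\ref{thm:cond}, there is an explicit $(m,\eps)$-universal ensemble of $2^d$ linear codes of length $n$ and redundancy at most $r$. Any given pattern of at most $m$ erasures is corrected by all but a $2\eps$ fraction of the codes.
\end{thm}

\begin{proof}
Let $f$ be the condenser with error $\eps/4$. If $m>n-\log(4/\eps)$ or $r\ge n$, the zero code suffices. Otherwise take $f_u$ to be surjective and let $C_u:=\ker f_u$. Given $|S|\le2^m$, apply Proposition~\ref{prop:scale} to the measure with mass $2^{-m}$ on each point of $S$. The overflow of its image is $2^{-m}(|S|-|f_u(S)|)$, so $\E_u|f_u(S)|\ge(1-\eps)|S|$. Since $|C_u+S|=|C_u||f_u(S)|$, this is \eqref{eq:univ}.

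For erasures, let $S$ be the space of vectors supported on the pattern. If $C_u$ fails, then $|f_u(S)|\le|S|/2$.
\end{proof}

Part (a), and part (b) with $p=\lceil\log n/\log\log n\rceil$, give the following.

\begin{coro}\label{coro:codes}
Let $c>0$ be a constant and $\eps=(\log n)^{-c}$. For all $m\le n$ there are explicit $(m,\eps)$-universal ensembles of linear codes
\begin{enumerate}
\item[(a)] of size $n^{O(\log\log n)}$ and redundancy $m+\log(1/\eps)+O(1)$;
\item[(b)] of size $\poly(n)$ and redundancy $m+O(n^{1-1/\log\log n})$.
\end{enumerate}
\end{coro}

Thus over any additive channel, including the binary symmetric channel, the first ensemble is within $O(\log\log n)$ check bits and $o(1)$ error of the best code for that channel. For error $n^{-c}$ and a constant gap $\alpha$ to capacity, the choice $p=\log(1/\alpha)+O(1)$ gives $n^{O(\log(1/\alpha))}$ codes, where \cite{Che09} needs $n^{O(1/\alpha)}$.

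\subsection{Nonlinear Codes}

If linearity is not required, part of the message can serve as a long seed, because the noise is independent of it. A single use of Proposition~\ref{prop:gates}(iii) is then enough. Carrying control randomness in the codeword is an idea of Guruswami and Smith \cite{GS16}. The tag below is the algebraic manipulation detection code of Cramer et al.\ \cite{CDFPW08}.

\begin{thm}\label{thm:nonlinear}
For every constant $\rho>0$ there is $c>0$ such that, for large $n$, $m\le(1-\rho)n$, and $\eps\ge2^{-cn}$, there is an explicit $(m,\eps)$-universal ensemble of $\poly(1/\eps)$ codes of redundancy $m+\lceil\log(1/\eps)\rceil+3$.
\end{thm}

\begin{proof}
Let $\Delta:=\lceil\rho n/4\rceil$. Let $L_u$ be an invertible extension of the $m\to_{\eps/8}m-\Delta$ condenser of Proposition~\ref{prop:gates}(iii). Lemma~\ref{lem:hash} with $r=1$ gives a map $g\colon\{0,1\}^k\to\F_2^m$, with $k\le\Delta+2\log n+4$, such that
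\[
\big|\E_w(-1)^{\langle g(w),x\rangle}\big|\le2^{-\Delta/2}\qquad\text{for all }x\ne0 .
\]
Put $T:=k+\lceil\log(1/\eps)\rceil+3$ and $s:=n-m-T$. For small $c$ we have $s\ge T$. A message is a pair $(w,v)\in\{0,1\}^k\times\F_{2^s}$, and we regard $w$ as an element of $\F_{2^s}$. Its encoding is $L_u^{-1}F(w,v)$, where
\[
F(w,v):=\big(g(w),\ v,\ [v^3+wv]_T\big)
\]
and $[\cdot]_T$ denotes the first $T$ bits. The redundancy is $m+T-k$, as claimed.

Let $|S|\le2^m$. By Proposition~\ref{prop:scale}, there are sets $S_u\subseteq L_u(S)$ with $\E_u|S_u|\ge(1-\eps/2)|S|$ in which at most $2^\Delta$ vectors share their first $m$ bits. Write $z=(z_1,z_2,z_3)$ according to the three parts of $F$. We count pairs of distinct triples with
\[
F(w,v)+z=F(w',v')+z',\qquad z,z'\in S_u .
\]
By Parseval's identity, the number of quadruples $(w,z,w',z')$ with $g(w)+z_1=g(w')+z'_1$ is at most
\[
2^{2k-m}|S_u|^2+2^{2k-\Delta}\cdot2^\Delta|S_u|\le2^{2k+1}|S| .
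\]
Fix such a quadruple. The second part forces $v'=v+\delta$, where $\delta:=z_2+z'_2$. The third part reads
\[
\big[\delta v^2+(\delta^2+w+w')v+\delta^3+w'\delta\big]_T=z_3+z'_3 .
\]
If $\delta=0$ and $w=w'$, the two triples coincide. Otherwise the polynomial in $v$ is nonconstant of degree at most two, so there are at most $2^{s-T+1}$ solutions. The number of pairs is therefore at most $2^{2k+s-T+2}|S|\le(\eps/2)|\cM||S|$. Hence $|C_u+S|\ge|\cM||S_u|-(\eps/2)|\cM||S|$, which gives \eqref{eq:univ}.
\end{proof}

The size is optimal up to the exponent whenever $2\le|\cM|\le2^m$. Indeed, let the noise be uniform on one code $C$ of the ensemble. Then $p^*=0$, while \eqref{eq:ml} and $|C+C|\le\binom{|C|}2+1$ show that $C$ has error at least $1/2$. So at least $1/(2\eps)$ codes are needed.

The table compares the ensembles for $\eps=1/\poly(\log n)$.

\begin{center}
\begin{tabular}{|l|l|l|l|}\hline
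Ensemble & Linear & Size & Redundancy\\\hline
\cite{Che09}, hashing & yes & $2^n$ & $m+O(\log(1/\eps))$\\
\cite{Che09}, using \cite{GUV09} & yes & $n^{O(1/\alpha)}$ & $(1+\alpha)m+O(\alpha^{-1}\log n)$\\
Corollary~\ref{coro:codes}(a) & yes & $n^{O(\log\log n)}$ & $m+\log(1/\eps)+O(1)$\\
Corollary~\ref{coro:codes}(b) & yes & $\poly(n)$ & $m+O(n^{1-1/\log\log n})$\\
Theorem~\ref{thm:nonlinear} & no & $\poly(1/\eps)$ & $m+\log(1/\eps)+O(1)$\\\hline
\end{tabular}
\end{center}

\section{Extractors With Optimal Entropy Loss}\label{sec:ext}

Theorem~\ref{thm:sort} controls the positions just before $m$ as well as those just after it. It therefore also yields extractors. The entropy loss in the next theorem is optimal up to an additive constant \cite{RT00}.

\begin{thm}\label{thm:ext}
For $2\le m\le n$ there is an explicit linear $(m,\eps)$-extractor on $\F_2^n$ with output length $m-2\log(1/\eps)-O(1)$ and seed length \eqref{eq:seed}.
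\end{thm}

\begin{proof}
Follow the proof of Theorem~\ref{thm:cond}(a), with Lemma~\ref{lem:hash}(b) in place of Lemma~\ref{lem:hash}(a) each time the latter is used. Applied to the state \eqref{eq:state}, it gives entropy $m-2t$ at position $m-2t$.
\end{proof}

For shorter seeds we finish with the block-source argument of Goldreich and Wigderson \cite{GW97}. The result is an extractor in the ordinary sense: its output is $\eps$-close to uniform, and we claim neither linearity nor strongness.

\begin{coro}
For every $p\ge1$ there is an explicit extractor for min-entropy $m$ with error $\eps$, seed length $O(d_p)$, and output length $m-O(m2^{-p}+d_p)$. In particular, for $\eps=1/\poly(\log n)$, a seed of length $O(\log n)$ extracts all but $O(mn^{-1/\log\log n}+\log n)$ bits.
\end{coro}

\begin{proof}
We may assume that $m$ is much larger than $m2^{-p}+d_p$. Up to error $2\eps$, Theorems~\ref{thm:guv} and~\ref{thm:sort} give a source of length $m$ and min-entropy $m-\Delta$. Split it as $(X_1,X_2)$, where $X_2$ has length $k$, a large constant times $\Delta+\log(m/\eps)$. Then $X_1$ has min-entropy $m-k-\Delta$. Except with probability $\eps$ over $X_1$, the conditional min-entropy of $X_2$ is at least $k-\Delta-\log(1/\eps)\ge3k/4$.

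The extractor of \cite{GUV09} obtains any constant fraction of the min-entropy of a $k$-bit source with a seed of length $O(\log(k/\eps))$. Use it on $X_2$ to get $k/2$ bits that are $2\eps$-close to being uniform and independent of $X_1$. These serve as the seed for Lemma~\ref{lem:hash}(c), applied to $X_1$. Finally, rescale $\eps$.
\end{proof}

\appendix

\subsection{Proof of Proposition~\ref{prop:scale}}

By scaling, assume $h=0$, and assume $\mu\ne0$. Let $t:=\lfloor1/|\mu|\rfloor\ge1/(2|\mu|)$. Let $\sigma$ be the sum of $t$ independent uniform translates $\mu_i$ of $\mu$, and put $\nu:=\min(\sigma,2^{-a})$.

On $[0,1]^t$ we have $(\sum_ix_i-1)_+\le\sum_{i<j}x_ix_j$. Indeed, this holds at the vertices, and in each variable the left side is convex and the right side affine. Hence
\[
\E|\sigma-\nu|\le2^a\sum_{i<j}\E\sum_x\mu_i(x)\mu_j(x)\le2^{a-n}\le\eps .
\]
Fix translates that attain this bound. The measure $\nu$ is dominated by a distribution of min-entropy $a$, so $\E_u\ov_{a'}(f_u\sigma)\le2\eps$. By linearity, each $f_u\mu_i$ is a translate of $f_u\mu$. Superadditivity gives $t\,\E_u\ov_{a'}(f_u\mu)\le2\eps$. \qed

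\subsection{Proof of Lemma~\ref{lem:hash}}

Let $k:=\max(r,\lceil\log(n/\delta)\rceil)$. For a seed $(y,v)\in\F_{2^k}^2$, output the first $r$ bits of $v\sum_ix_iy^{i-1}$. If $x\ne0$, the sum vanishes with probability at most $\delta$, and otherwise the output is uniform.

(a) By convexity we may assume that the source is uniform on $2^a$ points. With $r=a+t+1$ and $\delta=2^{-r}$, a given point collides with another with probability at most $2^{a+1-r}\le\eps$.

(b) With $r=a-2t$ and $\delta=2^{-a}$, the average collision probability of the output is at most $2^{-r}(1+2\eps^2)$. Apply the Cauchy-Schwarz inequality.

(c) With $r=a+2t+1$ and $\delta=2^{-r}$, take as rows of the extractor $n-r$ independent vectors of $\ker h_u$. The squared nontrivial Fourier coefficients of the source sum to at most $2^a$. Each lies in the row space with probability at most $2^{1-r}$. The average $\chi^2$-distance of the output from uniform is thus at most $\eps^2$. \qed

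\subsection{Proof of Corollary~\ref{coro:match}}

Take the matchings of Theorem~\ref{thm:by} and their inverses. For each of these $2d_0$ matchings, add the identity on the complement of its domain. Add $2d_0$ copies of the full identity. The union is a lazy, undirected, $4d_0$-regular multigraph with edge expansion bounded below by a constant. By Cheeger's inequality \cite{HLW06}, some constant power of it has all nontrivial normalized eigenvalues in $[0,\lambda]$. A uniform directed edge $(i,j)$ of this power satisfies $\E[\phi_i\psi_j]\le\E\phi\,\E\psi+\lambda\,\sd(\phi)\,\sd(\psi)$.

Compositions of monotone matchings are monotone matchings, so the edges of the power split into a constant number of them. Cut each into pieces of exactly $M'$ edges, discarding fewer than $M'$. For small $\gamma$, at most a $\lambda/2$ fraction of all edges is discarded. This increases the average of a nonnegative function by a factor of at most $1+\lambda$. The number of pieces is bounded by a constant. \qed

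\subsection{Proof of Lemma~\ref{lem:kakeya}}

We may assume that $s\ge1$ and $U\ne\emptyset$. We use the Schwartz-Zippel lemma with multiplicities \cite{DKSS13}: the multiplicities of a nonzero polynomial of degree at most $D$ at the points of $\F_q^s$ sum to at most $Dq^{s-1}$.

Suppose first that $|U|\ge q^s/2$. We claim that $|E|\ge(\delta q/4)^s$. If not, then for large $k$ and $D:=\lceil\delta qk/2\rceil-1$ we have $\binom{D+s}s>|E|\binom{2k+s-1}s$. So some nonzero polynomial of degree at most $D$ vanishes with multiplicity $2k$ on $E$. Each of its Hasse derivatives of order below $k$ vanishes with multiplicity at least $k$ on $E$. On each of the given lines, such a derivative has at least $\delta qk>D$ zeros counted with multiplicity, so it vanishes identically there. The polynomial thus has multiplicity at least $k$ on $U$. This gives $kq/2\le D$, a contradiction.

In general, a union of $t=\lceil q^s/|U|\rceil$ random translates of $U$ has expected density at least $1-1/e>1/2$. Apply the claim to such a union and the corresponding union of translates of $E$. We get $t|E|\ge(\delta q/4)^s$, and hence $|U|\le2(4/\delta)^s|E|\le(8/\delta)^s|E|$. \qed

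\begin{thebibliography}{99}

\bibitem{AKS83} M. Ajtai, J. Koml\'os, and E. Szemer\'edi, ``Sorting in $c\log n$ parallel steps,'' \emph{Combinatorica}, vol. 3, 1983.

\bibitem{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad, and R. Peralta, ``Simple constructions of almost $k$-wise independent random variables,'' \emph{Random Struct. Algorithms}, vol. 3, 1992.

\bibitem{Ari09} E. Ar{\i}kan, ``Channel polarization: A method for constructing capacity-achieving codes for symmetric binary-input memoryless channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, 2009.

\bibitem{BZ20} B. Bauwens and M. Zimand, ``Universal codes in the shared-randomness model for channels with general distortion capabilities,'' arXiv:2007.02330.

\bibitem{BY13} J. Bourgain and A. Yehudayoff, ``Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders,'' \emph{Geom. Funct. Anal.}, vol. 23, pp. 1--41, 2013.

\bibitem{CRVW02} M. Capalbo, O. Reingold, S. Vadhan, and A. Wigderson, ``Randomness conductors and constant-degree lossless expanders,'' in \emph{Proc. STOC}, 2002.

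\bibitem{CCS25} Y. Chen, M. Cheraghchi, and N. Shagrithaya, ``Optimal erasure codes and codes on graphs,'' arXiv:2504.03090.

\bibitem{CW26} K. Cheng and R. Wu, ``Matrix samplers and quantum-proof extractors: Their correspondence and almost-optimal constructions,'' arXiv:2610.37122.

\bibitem{Che09} M. Cheraghchi, ``Capacity achieving codes from randomness condensers,'' arXiv:0901.1866. Preliminary version in \emph{Proc. ISIT}, 2009.

\bibitem{CDG26} G. Cohen, D. Doron, and N. Goldgraber, ``Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers,'' arXiv:2609.32834.

\bibitem{CDFPW08} R. Cramer, Y. Dodis, S. Fehr, C. Padr\'o, and D. Wichs, ``Detection of algebraic manipulation with applications to robust secret sharing and fuzzy extractors,'' in \emph{Proc. EUROCRYPT}, 2008.

\bibitem{DKSS13} Z. Dvir, S. Kopparty, S. Saraf, and M. Sudan, ``Extensions to the method of multiplicities, with applications to Kakeya sets and mergers,'' \emph{SIAM J. Comput.}, vol. 42, 2013.

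\bibitem{DS11} Z. Dvir and A. Shpilka, ``Towards dimension expanders over finite fields,'' \emph{Combinatorica}, vol. 31, 2011.

\bibitem{DW11} Z. Dvir and A. Wigderson, ``Kakeya sets, new mergers, and old extractors,'' \emph{SIAM J. Comput.}, vol. 40, 2011.

\bibitem{EOT10} J. Ellenberg, R. Oberlin, and T. Tao, ``The Kakeya set and maximal conjectures for algebraic varieties over finite fields,'' \emph{Mathematika}, vol. 56, 2010.

\bibitem{GW97} O. Goldreich and A. Wigderson, ``Tiny families of functions with random properties: A quality-size trade-off for hashing,'' \emph{Random Struct. Algorithms}, vol. 11, 1997.

\bibitem{GS16} V. Guruswami and A. Smith, ``Optimal rate code constructions for computationally simple channels,'' \emph{J. ACM}, vol. 63, 2016.

\bibitem{GUV09} V. Guruswami, C. Umans, and S. Vadhan, ``Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes,'' \emph{J. ACM}, vol. 56, 2009.

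\bibitem{HLW06} S. Hoory, N. Linial, and A. Wigderson, ``Expander graphs and their applications,'' \emph{Bull. Amer. Math. Soc.}, vol. 43, 2006.

\bibitem{LZ23} X. Li and Y. Zhong, ``Explicit directional affine extractors and improved hardness for linear branching programs,'' arXiv:2304.11495.

\bibitem{LRVW03} C.-J. Lu, O. Reingold, S. Vadhan, and A. Wigderson, ``Extractors: Optimal up to constant factors,'' in \emph{Proc. STOC}, 2003.

\bibitem{RT00} J. Radhakrishnan and A. Ta-Shma, ``Bounds for dispersers, extractors, and depth-two superconcentrators,'' \emph{SIAM J. Discrete Math.}, vol. 13, 2000.

\bibitem{RVW02} O. Reingold, S. Vadhan, and A. Wigderson, ``Entropy waves, the zig-zag graph product, and new constant-degree expanders,'' \emph{Ann. of Math.}, vol. 155, 2002.

\bibitem{SZ99} A. Srinivasan and D. Zuckerman, ``Computing with very weak random sources,'' \emph{SIAM J. Comput.}, vol. 28, 1999.

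\bibitem{TU12} A. Ta-Shma and C. Umans, ``Better condensers and new extractors from Parvaresh--Vardy codes,'' in \emph{Proc. CCC}, 2012.

\bibitem{WZ99} A. Wigderson and D. Zuckerman, ``Expanders that beat the eigenvalue bound: Explicit construction and applications,'' \emph{Combinatorica}, vol. 19, 1999.

\end{thebibliography}

\end{document}
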